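\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{ques}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbD}{\mathbb D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
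\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fX}{\mathfrak X}
\newcommand{\rH}{\mathrm H}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\pD}{{}^{\mathrm p}D}
\newcommand{\ptau}{{}^{\mathrm p}\tau}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Plurigenera over the Witt vectors]{Invariance of plurigenera for minimal models over the Witt vectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a perfect field of characteristic $p$, and let $X$ be a smooth projective scheme of relative dimension $n$ over $W(k)$ whose canonical bundle is nef, and semiample on the generic fiber. We prove that if $p\geq n+3$, then the two fibers of $X$ have the same plurigenera $P_m$ for all $m\geq 2$. This extends to families over unramified regular bases. For $n\geq 2$, the statement fails at every prime $p\leq n+1$.
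\end{abstract}

\maketitle

\section{Introduction}

Let $W=W(k)$ be the ring of Witt vectors of a perfect field $k$ of characteristic $p$, $K$ its fraction field, and $X$ a smooth projective $W$-scheme of relative dimension $n$ with canonical bundle $\omega=\Omega^n_{X/W}$. In this paper we show that, when $X$ is a minimal model and $n$ is small compared with $p$, the higher plurigenera of $X_K$ are preserved by reduction modulo $p$.

\subsection{Classical invariance of plurigenera}

The plurigenera of a smooth projective variety $V$ are the numbers $P_m(V)\coloneqq\dim \rH^0(V,\omega_V^m)$. Over the complex numbers they do not change under deformation.

\begin{theorem}[\cite{Siu1,Siu2}]\label{thm-Siu}
In a smooth projective family over a connected complex variety, $P_m$ is constant for every $m\geq 1$.
\end{theorem}

The case of a semiample canonical bundle had been obtained earlier by Hodge theory (\cite{Levine,Nakayama}). In mixed characteristic the theorem is false, even in that case: the geometric genus can jump for canonically polarized surfaces (\cite{Suh}), and all sufficiently divisible plurigenera can jump for threefolds (\cite{Brivio2}). On the other hand, much of Hodge theory survives when the base is unramified and the dimension is less than $p$. This leads to the following question.

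\begin{ques}\label{ques-main}
Suppose that $X$ is a good minimal model over $W$, and that $p$ is large in terms of $n$ alone. Is $P_m(X_k)=P_m(X_K)$ for all $m\geq 2$, or at least for all sufficiently divisible $m$?
\end{ques}

\subsection{The main results}

We answer Question \ref{ques-main} affirmatively, and we need semiampleness only in characteristic zero. When $\omega_{X_K}$ is semiample, its \emph{index} $\iota$ is the greatest common divisor of the integers $a\geq1$ for which $\omega_{X_K}^a$ is globally generated.

\begin{theorem}\label{thm-main}
Assume that $\omega_{X_k}$ is nef and $\omega_{X_K}$ is semiample. Let $m\geq 2$, and suppose that one of the following holds:
\begin{enumerate}
\item[(1)] $p\geq n+3$;
\item[(2)] $p=n+2$, and the largest power of $p$ dividing $\iota$ divides $m$.
\end{enumerate}
Then $\rH^1(X,\omega^m)$ is torsion free. Equivalently, $\rH^0(X,\omega^m)\to \rH^0(X_k,\omega^m)$ is surjective, that is,
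\[
P_m(X_k)=P_m(X_K).
\]
\end{theorem}

\begin{rem}\label{rem-abundance}
If $\omega_{X_k}$ is nef, so is $\omega_{X_K}$. The second assumption is therefore the abundance conjecture for $X_K$. If $X_K$ is of general type, it holds with $\iota=1$ by the basepoint-free theorem, so we obtain all $m\geq2$ whenever $p\geq n+2$. It also holds for $n\leq 3$ (\cite{Kawamata}). A proof in all dimensions is announced in \cite{OpenAI}, which we do not use.
\end{rem}

The value $m=1$ must be excluded. Indeed, for a Godeaux--Serre surface over $W$ with fundamental group $\Z/p\Z$, the number $h^1(\cO)$ jumps while $\chi(\cO)$ does not (cf.\ \cite{Suh}). The bound on $p$ is within one of being optimal.

\begin{theorem}\label{thm-sharp}
Let $n\geq2$, let $p\leq n+1$, and let $k$ be algebraically closed. There is a smooth projective $W$-scheme $X$ of relative dimension $n$, with $\omega$ semiample, such that $P_m(X_k)>P_m(X_K)$ for every positive $m\equiv 1 \pmod p$.
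\end{theorem}

We do not know whether all $P_m$ with $m\geq 2$ are invariant in the one remaining case, where $p=n+2$ divides $\iota$.

\subsection{Historical remarks and strategy of the proof}

Katsura--Ueno \cite{KU} proved that the Kodaira dimension of a surface is invariant in mixed characteristic, and found elliptic surfaces whose plurigenera jump. Invariance of sufficiently divisible plurigenera is known for large classes of surface pairs (\cite{EH,BBS}), while \cite{Brivio1,Kollar,Brivio2} give counterexamples in positive and mixed characteristic. The construction of \cite{Brivio1} starts from a torsion line bundle which becomes trivial on the special fiber; in mixed characteristic, for odd $p$, this requires a ramified base.

In arbitrary dimension, the closest results known to us are the following. If $\omega$ is ample, Theorem \ref{thm-main} is a consequence of the vanishing theorem of Deligne--Illusie--Raynaud \cite{DI}. Brivio \cite{Brivio2} showed, assuming the minimal model and abundance conjectures over the base, that sufficiently divisible pluricanonical forms lift after being raised to a fixed power of $p$. He also showed that they lift if $\omega_{X_k}$ is semiample and its contraction $f$ satisfies $R^1f_*\cO_{X_k}=0$. Theorem \ref{thm-main} makes no assumption on the singularities of the canonical model or on the fibers of the Iitaka fibration, and it does not use the minimal model program in characteristic $p$.

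Our proof moves the obstruction to the rigid analytic generic fiber, where the Iitaka fibration $f\colon X_K\to Y$ can be studied topologically. Suppose for simplicity that $\omega$ is the pull-back of an ample line bundle on a model of $Y$, and let $\tau\in \rH^1(X,\omega^m)$ be a torsion class. Since $W$ is unramified and $n<p$, the section $1$ of $\Omega^n\otimes\omega^{-1}$ gives a class
\[
\theta\in \rH^n(X^{\ad},\omega^{-1}\otimes\cO^+/p),
\]
and multiplication by $\theta$ on coherent cohomology is injective up to a factor $p^{n/(p-1)}$. We show that $\tau\cup\theta$ is almost zero, in three steps.
\begin{enumerate}
\item[(a)] Since $R^1f_*\Z_p$ is torsion free, $\tau$ comes from $Y$.
\item[(b)] Since $\omega^{-1}$ is negative on $Y$, a vanishing theorem forces $\theta$ to come from the perverse truncation $\ptau^{\leq n}Rf_*\F_p$.
\item[(c)] Since $\omega^{m-1}$ is positive on $Y$, the dual vanishing theorem kills the group of degree $n+1$ which then contains $\tau\cup\theta$.
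\end{enumerate}
Step (b) replaces the decomposition theorem, which fails with $\F_p$-coefficients. It is the step that uses that our line bundle is the canonical one.

The vanishing theorem in question is Bhatt's almost Kodaira vanishing (see \cite[Thm.~2.1.1]{LanPan}), which belongs to the $p$-adic Riemann--Hilbert theory of Bhatt--Lurie (\cite{Bhatt1,Bhatt2}). In general only a power $\omega^N$ descends to $Y$, and $p$ may divide $N$, so we extend that theorem to sheaves twisted by an $N$-th root of $\cO(1)$. The class $\theta$ comes from the version of the Deligne--Illusie decomposition in \cite{BMS,Min}. A related result in the range $p>n$ is the perfectoid splitting of Calabi--Yau hypersurfaces proved by Yoshikawa \cite{Yoshikawa}.

\subsection{Applications}

The first application concerns bases of higher dimension, such as smooth $\Z$-schemes or the spectrum of $W[\![t_1,\dots,t_d]\!]$.

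\begin{theorem}\label{thm-family}
Let $S$ be a connected regular noetherian scheme, flat over $\Z$, such that $S\otimes\F_\ell$ is regular for every prime $\ell$. Let $\pi\colon X\to S$ be smooth and projective of relative dimension $n$, and suppose that $(n+2)!$ is invertible on $S$. If $\omega_{X/S}$ is nef on all fibers and semiample on those of characteristic zero, then for every $m\geq2$ the sheaf $\pi_*\omega_{X/S}^m$ is locally free and commutes with arbitrary base change.
\end{theorem}

In particular, the plurigenera $P_m$ with $m\geq2$ are constant in every family pulled back from such a family, whether in equal characteristic or over an arbitrarily ramified base.

The second application is a case of Kawamata--Viehweg vanishing in characteristic $p$.

\begin{theorem}\label{thm-vanishing}
Let $X$ be smooth and projective over $W$ of relative dimension $n\leq p-2$. If $\omega_{X_k}$ is nef and big, then $\rH^1(X_k,\omega^m)=0$ for all $m\geq 2$.
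\end{theorem}

\subsection{Outline}

Section \ref{sec-vanishing} introduces twisted sheaves on projective space and proves the two vanishing theorems for them. Section \ref{sec-nef} shows that the lattice defined by a nef line bundle can be approximated by lattices generated by sections. Section \ref{sec-main} constructs $\theta$, carries out steps (a)--(c), and proves Theorem \ref{thm-main}. Section \ref{sec-app} contains the applications and the examples. The results from $p$-adic geometry that we quote are stated in Appendix \ref{appendix}.

\subsection{Notations}

Let $C$ be the completed algebraic closure of $K$, with ring of integers $\cO_C$, maximal ideal $\fm$, and valuation $v$ normalized by $v(p)=1$. We fix elements $p^a\in C$ of valuation $a$ for $a\in\Q$. We set $\varpi\coloneqq\zeta_p-1$, so that $v(\varpi)=1/(p-1)$. A module or sheaf is \emph{almost zero}, written $\approx0$, if it is killed by $\fm$. Tate twists are trivialized throughout.

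For a scheme $Z$ of finite type over $C$, we write $Z^{\ad}$ for the associated adic space with its \'etale site; $X^{\ad}$ means $(X_C)^{\ad}$. An \'etale sheaf on $Z$ and its pull-back to $Z^{\ad}$ have the same name. A line bundle $L$ on a proper model of $Z$ gives an invertible $\cO^+$-module $L^+$ on $Z^{\ad}$. We use the middle perversity, so $\cF\in\pD^{\leq r}$ means that $\dim\Supp\cH^i(\cF)\leq r-i$ for all $i$.

\section{Twisted sheaves and almost vanishing on projective space}\label{sec-vanishing}

Throughout this section, $P=\bbP^M_C$ has coordinates $x_0,\dots,x_M$ and its standard model over $\cO_C$. The goal is Theorem \ref{thm-twisted}.

\subsection{Almost Kodaira vanishing}

The next proposition is Bhatt's theorem together with its dual form. We derive it from the results in Appendix \ref{appendix}. For $\cF\in D^b_c(P,\F_p)$ and $b\in\Z$, set
\[
T_b(\cF)\coloneqq R\Gamma(P^{\ad},\cF\otimes_{\F_p}\cO(b)^+/p).
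\]

\begin{proposition}\label{prop-untwisted}
Let $b>0$.
\begin{enumerate}
\item[(1)] If $\cF\in\pD^{\leq0}$, then $\rH^j(T_b(\cF))\approx0$ for $j>0$.
\item[(2)] If $\cF\in\pD^{\geq0}$, then $\rH^j(T_{-b}(\cF))\approx0$ for $j<0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Both parts use the following d\'evissage. Let $u\colon U\to P$ be a smooth connected locally closed subvariety, and $\cL$ an $\F_p$-local system on $U$. There is a connected finite \'etale cover $\rho\colon U'\to U$ of degree prime to $p$ on which $\cL$ is unipotent. Hence $u_!\cL$ is a direct summand of an iterated extension of copies of $u_!\rho_*\F_p$.

(1) It suffices to show that $\rH^j(T_b(\cF))\approx0$ for $j>d$ when $\cF$ is a sheaf with support of dimension at most $d$. We induct on $d$. By the inductive hypothesis, the assertion is unchanged if $\cF$ is replaced by a subsheaf whose quotient has support of dimension less than $d$. By the d\'evissage, we may thus assume $\cF=g_*\F_p$, where $g\colon Z\to P$ is finite and $Z$ is a normal variety of dimension $d$. Choose a flat model of $Z$ which is finite over $\bbP^M_{\cO_C}$, and let $L$ be the pull-back of $\cO(b)$, which is ample. By Theorem \ref{thm-primitive}, we must show that $\rH^j(Z^{\ad},L^+/p)\approx0$ for $j>d$.

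Let $q$ be a large power of $p$. By Theorem \ref{thm-coherent}, Serre vanishing on the model modulo $p$, and the Leray spectral sequence, $\rH^j(Z^{\ad},(L^q)^+/p)$ is killed by $p^{1/2}$ for $j>d$. Raising to the $q$-th power is a semilinear isomorphism of \'etale sheaves $L^+/p^{1/q}\simeq (L^q)^+/p$. So $\rH^j(Z^{\ad},L^+/p^{1/q})$ is killed by $p^{1/(2q)}$ for $j>d$.

Suppose that $H=\rH^j(Z^{\ad},L^+/p)$ is not almost zero for some $j>d$, and take $j$ maximal. The sheaf $L^+/p^{1/q}$ has a left resolution by copies of $L^+/p$, with differentials alternately $p^{1/q}$ and $p^{1-1/q}$. Hence $H/p^{1/q}H\to \rH^j(Z^{\ad},L^+/p^{1/q})$ is an almost isomorphism. It follows that $H'\coloneqq p^{3/(4q)}H$ satisfies $H'\subset p^{1/q}H=p^{1/(4q)}H'$. Since $pH=0$, we get $H'=0$. This holds for all large $q$, so $H\approx0$, a contradiction.

(2) Let $\bbD$ denote Verdier duality on $P$. Evaluation, the trace map of $P$ and Theorem \ref{thm-primitive} give a natural transformation of exact functors
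\begin{equation}\label{eq-duality}
T_{-b}(\cF)\longrightarrow R\Hom_{\cO_C/p}(T_b(\bbD\cF),\cO_C/p)
\end{equation}
with values in the almost derived category. By (1), it suffices to prove that \eqref{eq-duality} is an isomorphism for all $\cF$. The objects for which this holds form a thick subcategory. By the d\'evissage, resolution of singularities, and induction on the dimension of the support, we may assume $\cF=Rg_*\F_p$, where $g\colon Z\to P$ and $Z$ is smooth, projective and connected, say of dimension $d$.

Then $\bbD\cF=Rg_*\F_p[2d]$. By Theorem \ref{thm-primitive}, the map \eqref{eq-duality} comes from the cup product pairing of Theorem \ref{thm-duality}, with $L=g^*\cO(b)$, formed using the \'etale trace of $Z$. This trace identifies the top cohomology $\rH^{2d}(Z^{\ad},\cO^+/p)$ almost with $\cO_C/p$. So the trace in Theorem \ref{thm-duality} is a scalar multiple of it. A scalar multiple of \eqref{eq-duality} is therefore an isomorphism, and hence so is \eqref{eq-duality}.
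\end{proof}

\subsection{Change of coefficients}

Fix a positive integer $N$ divisible by $p$. Let $\fo\coloneqq\Z_p[\zeta_N]\subset\cO_C$ and $\Lambda\coloneqq\fo/p$. Since $\fo$ is a discrete valuation ring and $\cO^+$ is torsion free, the functor $-\otimes_{\fo}\cO^+$ is exact.

\begin{lemma}\label{lem-coeff}
\begin{enumerate}
\item[(1)] Proposition \ref{prop-untwisted} holds for $\cF\in D^b_c(P,\Lambda)$, with $\cF\otimes_{\fo}\cO(\pm b)^+$ as coefficients.
\item[(2)] Theorem \ref{thm-primitive} holds for constructible torsion sheaves of $\fo$-modules, with $-\otimes_{\fo}\cO^+$ in place of $-\otimes_{\F_p}\cO^+/p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\fo=\Z_p[x]/(h)$, and factor $h=(x-\zeta_N)h_1$ in $\cO_C[x]$. Set $E\coloneqq\Lambda\otimes_{\F_p}\cO^+/p=(\cO^+/p)[x]/(h)$. The periodic complex
\[
\cdots\longrightarrow E\xrightarrow{x-\zeta_N}E\xrightarrow{\ h_1\ }E\xrightarrow{x-\zeta_N}E\longrightarrow\cdots
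\]
is exact, because both factors are monic. The image of $h_1$ is isomorphic to $\cO^+/p$, and the image of $x-\zeta_N$ is the kernel of $E\to\cO^+/p$. Both are flat over $\Lambda$, so the complex stays exact after tensoring with any sheaf of $\Lambda$-modules $\cF$. Thus $\cF\otimes_{\fo}\cO^+$ has functorial left and right resolutions with all terms equal to $\cF\otimes_{\F_p}\cO^+/p$.

The left resolution and finiteness of cohomological dimension give the first half of (1). The right resolution gives the second half. It also gives (2) for sheaves killed by $p$, and the general case follows by filtering.
\end{proof}

\subsection{Twisted sheaves}\label{subsec-twisted}

Let $U_i\coloneqq\{x_i\neq0\}\subset P$, and let $U_i^+\subset P^{\ad}$ be the affinoid on which $|x_j/x_i|\leq1$ for all $j$. On $U_i\cap U_j$, let $\cL_{ij}$ be the rank one $\fo$-local system generated by symbols $[y]$, where $y^N=x_i/x_j$, subject to $[\zeta y]=\zeta[y]$ for $\zeta\in\mu_N$. Multiplication of roots gives $\cL_{ij}\otimes\cL_{jl}=\cL_{il}$.

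\begin{defn}
Let $b\in\Z$. A \emph{$b$-twisted sheaf} $\cF$ consists of sheaves of $\Lambda$-modules $\cF_i$ on $U_i$ and isomorphisms $\cF_i\simeq\cF_j\otimes_\fo\cL_{ij}^b$ on $U_i\cap U_j$ satisfying the cocycle condition. We write $D^b_c(P,\Lambda)_b$ for the bounded derived category of such sheaves with constructible cohomology.
\end{defn}

Over any $U_i$ these are ordinary sheaves. The functors attached to locally closed immersions are thus defined as usual, and gluing along strata as in \cite[\S\S1.4, 2.2]{BBD} gives a perverse $t$-structure on $D^b_c(P,\Lambda)_b$ which restricts to the usual one on each $U_i$. We impose no condition on Tor dimension. Twists add under tensor product.

On $U_i^+\cap U_j^+$ the function $x_i/x_j$ is a unit of $\cO^+$, so $[y]\mapsto y$ trivializes $\cL_{ij}\otimes_\fo\cO^+$. Using its $b$-th power, we glue the sheaves $\cF_i\otimes_\fo\cO^+$ on the $U_i^+$ to an $\cO^+/p$-module $\Phi_b(\cF)$ on $P^{\ad}$. The functors $\Phi_b$ are exact and compatible with derived tensor products. Note that $\Phi_b$ depends on $b$ itself and not only on its class modulo $N$; it plays the role of a twist by $\cO(b/N)^+$.

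Twisted sheaves arise as follows. Let $Z$ be a proper $C$-scheme, $B$ a line bundle on $Z$, and $s_0,\dots,s_M$ sections generating $B^N$. These data determine:
\begin{itemize}
\item a morphism $g=(s_0:\dots:s_M)\colon Z\to P$;
\item rank one $\fo$-local systems $\cN_i$ on $g^{-1}(U_i)$, generated by symbols $[t]$, where $t$ is a local section of $B$ with $t^N=s_i$, subject to $[\zeta t]=\zeta[t]$;
\item an invertible $\cO^+$-submodule $\cB$ of $B$ on $Z^{\ad}$, generated over $U_i^+$ by any such $t$.
\end{itemize}
We have $\cN_i=\cN_j\otimes g^*\cL_{ij}$, and $[t]\mapsto t$ identifies $\cN_i\otimes_\fo\cO^+$ with $\cB$ over $U_i^+$. For a $b$-twisted sheaf $\cF$, the sheaves $g^*\cF_i\otimes\cN_i^{-b}$ glue to an ordinary sheaf $g_b^*\cF$ on $Z$. The functor $g_b^*$ is exact and compatible with tensor products, and its right adjoint is $g_{b*}\cG=(g_*(\cG\otimes\cN_i^b))_i$. By construction, the pull-back of the $\cO^+/p$-module $\Phi_b(\cF)$ to $Z^{\ad}$ is $g_b^*\cF\otimes_\fo\cB^b$.

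\begin{lemma}\label{lem-comparison}
For $\cG\in D^b_c(Z,\Lambda)$, the adjunction map $\Phi_b(Rg_{b*}\cG)\to Rg^{\ad}_*(\cG\otimes_\fo\cB^b)$ is an almost isomorphism.
\end{lemma}

\begin{proof}
Over $U_i^+$, this is Lemma \ref{lem-coeff}(2) for $\cG\otimes\cN_i^b$.
\end{proof}

\subsection{Vanishing for twisted sheaves}

\begin{theorem}\label{thm-twisted}
Let $\cF\in D^b_c(P,\Lambda)_b$.
\begin{enumerate}
\item[(1)] If $b>0$ and $\cF\in\pD^{\leq0}$, then $\rH^j(P^{\ad},\Phi_b\cF)\approx0$ for $j>0$.
\item[(2)] If $b<0$ and $\cF\in\pD^{\geq0}$, then $\rH^j(P^{\ad},\Phi_b\cF)\approx0$ for $j<0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Apply \S\ref{subsec-twisted} to $Z=P$, $B=\cO(1)$ and $s_i=x_i^N$. The resulting map $g\colon P\to P$ is finite, the $\cN_i$ are trivial, and $\cB=\cO(1)^+$. By Lemmas \ref{lem-comparison} and \ref{lem-coeff}(1), assertion (1) holds for $g_{b*}\cG$ with $\cG\in\pD^{\leq0}$, and assertion (2) holds for $g_{b*}\cG$ with $\cG\in\pD^{\geq0}$.

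Let $u\colon O\to P$ be an orbit of the standard torus, and $u'\colon O'\to P$ its reduced inverse image under $g$. Then $\rho\colon O'\to O$ is finite \'etale and surjective. Since $O$ lies in some $U_i$, we may identify twisted complexes on $O$ with ordinary ones.

For (1), we use descending induction on $j>0$, for all $\cF$ at once. The induction starts because $\pD^{\leq0}\subset D^{\leq0}$ and $P^{\ad}$ has finite cohomological dimension. The complex $\cF$ is an iterated extension of the complexes $u_!\cE$, where $O$ runs over the orbits and $\cE=u^*\cF\in\pD^{\leq0}$. The trace $\rho_*\Lambda\to\Lambda$ is surjective with locally free kernel. It gives a triangle
\[
\cF'\longrightarrow g_{b*}(u'_!\rho^*\cE)\longrightarrow u_!\cE
\]
in which $\cF'$ and $u'_!\rho^*\cE$ lie in $\pD^{\leq0}$. After applying $\Phi_b$, the group $\rH^j$ of the middle term and the group $\rH^{j+1}$ of the first are almost zero. This proves (1).

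For (2), we use ascending induction on $j<0$, which starts because $\pD^{\geq0}\subset D^{\geq-M}$. Now $\cF$ is an iterated extension of the complexes $Ru_*\cE$ with $\cE=Ru^!\cF\in\pD^{\geq0}$. The map $\Lambda\to\rho_*\Lambda$ is injective with locally free cokernel. It gives a triangle
\[
Ru_*\cE\longrightarrow g_{b*}(Ru'_*\rho^*\cE)\longrightarrow\cF'
\]
in which $\cF'$ and $Ru'_*\rho^*\cE$ lie in $\pD^{\geq0}$, and we conclude in the same way.
\end{proof}

\begin{rem}\label{rem-unbounded}
By finiteness of cohomological dimension, (1) also holds for complexes with constructible cohomology which satisfy the support condition but are not bounded below.
\end{rem}

\section{Nef line bundles and approximation of lattices}\label{sec-nef}

The results of \S\ref{sec-vanishing} apply to lattices $\cB$ defined by sections. Here we show that the lattice of a nef line bundle is arbitrarily close to one of these. If the line bundle is semiample on $X$ itself, there is nothing to prove.

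\begin{proposition}\label{prop-approx}
Let $X$ be a connected smooth projective $W$-scheme, and $L$ a line bundle on $X$ which is nef on $X_k$ and semiample on $X_K$. For every rational $\eps>0$, there are an integer $N\geq1$ divisible by $p$ and sections $s_0,\dots,s_M$ generating $L_K^N$ whose lattice satisfies
\[
p^\eps L^+\subset\cB\subset L^+.
\]
\end{proposition}

We may replace $L$ by a power. So we may assume that $L_K=f^*A$, where $f\colon X_K\to Y$ is surjective with geometrically connected fibers and $A$ is very ample. Let $(Y_0,A_0)$ be a flat projective model of $(Y,A)$ with $A_0$ ample, and let $X'\subset X\times_WY_0$ be the closure of the graph of $f$. On $X'$ we have $L=f^*A_0\otimes\cO(G)$ for a Cartier divisor $G$ which is \emph{vertical}, that is, supported on the special fiber. The main point is that $G$ descends to a model of $Y$.

\begin{lemma}\label{lem-descent}
There are a blow-up $Y_1\to Y_0$ with vertical center, a vertical Cartier divisor $G_1$ on $Y_1$, and an integer $b\geq1$, such that $bG$ and $G_1$ have the same pull-back to the normalization $X''$ of the closure of $X_K$ in $X'\times_{Y_0}Y_1$.
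\end{lemma}

We first deduce the proposition.

\begin{proof}[Proof of Proposition \ref{prop-approx}]
The line bundle $A_1\coloneqq A_0^b(G_1)$ on $Y_1$ pulls back to $L^b$ on $X''$. Since $X''\to Y_1$ is surjective, $A_1$ is nef on the special fiber. Choose an ample line bundle on $Y_1$ of the form $A_2=A_0^c(-E)$, with $c\geq1$ and $E$ vertical. Then $A_1^a\otimes A_2$ is ample for all $a\geq0$. Its pull-back to $X''$ is $L^{ab+c}(D)$, where $D$ is a vertical divisor independent of $a$. After adding a multiple of $\mathrm{div}(p)$ to $E$, we have $-e\,\mathrm{div}(p)\leq D\leq0$ for some $e\geq0$.

Choose $r$ divisible by $p$ such that $(A_1^a\otimes A_2)^r$ is globally generated. Its generators give sections of $L_K^N$, with $N=r(ab+c)$, whose lattice satisfies $p^{e/(ab+c)}L^+\subset\cB\subset L^+$. It remains to take $a$ large.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-descent}]
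Let $T$ be the normalization of the reduced closure of $X_K\times_YX_K$ in $X'\times_{Y_0}X'$. We claim that the two pull-backs of $G$ to $T$ agree. This can be checked in codimension one. So let $V$ be an excellent discrete valuation ring dominating $W$, and let $x,x'\in X'(V)$ have the same image in $Y_0(V)$. We must show that $x^*G=x'^*G$.

The generic points of $x$ and $x'$ are joined by a chain of curves in a geometric fiber of $f$. After a finite extension of $V$, we may thus assume that $x$ and $x'$ come from sections of a regular proper flat curve $\cC$ over $V$, with geometrically connected generic fiber, which maps to $X'\times_{Y_0}\Spec V$. On $\cC$ we have $\cO(G)\simeq L$. This bundle has degree zero on the generic fiber and is nef on the closed fiber, so it has degree zero on every component of the closed fiber. By Zariski's lemma, $G|_\cC$ is a rational multiple of the closed fiber. The claim follows.

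For the rest of this proof we use adic spaces over $K$. For $x\in X_K^{\ad}$, let $|G(x)|$ be the value at $x$ of a local equation of $G$ at the center of $x$ on $X'$. Let $y\in Y^{\ad}$. Any two points $x,x'$ over $y$ come from a point of $T$ with values in a valuation ring, so $|G(x)|=|G(x')|$ in its value group by the claim. Moreover, there is a point over $y$ whose completed residue field is finite over that of $y$. Hence there are $b\geq1$ and an invertible function $h$ near $y$ such that $|G|^b=|f^*h|$ on the fiber over $y$. This is an open condition, and $f$ is a closed map, so the equality holds over a neighborhood of $y$.

By quasi-compactness we may use one $b$ for all $y$. Since $f$ is surjective, the modules $h^{-1}\cO^+$ glue to an invertible $\cO^+$-submodule of $\cO_{Y^{\ad}}$. The ringed space $(Y^{\ad},\cO^+)$ is the inverse limit of the admissible blow-ups of the completion of $Y_0$ (\cite[Thm.~2.22]{Scholze0}), and these are completions of blow-ups with vertical center. So this submodule is $\cO(G_1)^+$ for some $Y_1$ and $G_1$. The generic points of the special fiber of $X''$ define points of $X_K^{\ad}$, so $bG$ and $G_1$ agree on $X''$.
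\end{proof}

\section{The class $\theta$ and the proof of the main theorem}\label{sec-main}

In this section we carry out steps (a)--(c) of the introduction. By flat base change and passage to connected components, we may assume that $k$ is algebraically closed and $X$ is connected. We may also assume $1\leq n\leq p-2$.

\subsection{The class $\theta$}

For a line bundle $L$ on $X$, a class in $\rH^j(X_k,L)$ pulls back to a class in $\rH^j(X^{\ad},L^+/p)$, which we denote by the same letter.

\begin{proposition}\label{prop-theta}
There is a class $\theta\in \rH^n(X^{\ad},(\omega^{-1})^+/p)$ with the following property. If $\gamma\in \rH^j(X_k,L)$ is nonzero and $c\in\cO_C$ satisfies $\fm c\cdot(\gamma\cup\theta)=0$, then
\[
v(c)+\frac{n}{p-1}\geq1.
\]
\end{proposition}

\begin{proof}
Let $\fX$ and $\cR=R\nu_*\widehat\cO^+$ be as in Theorem \ref{thm-HT}. That theorem gives maps
\[
\omega[-n]\longrightarrow L\eta_\varpi\cR\longrightarrow\tau^{\leq n}\cR\longrightarrow\bigl(\cH^n(\cR)/\cH^n(\cR)[\varpi]\bigr)[-n]\simeq\omega[-n]
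\]
in $D(\cO_\fX)$, whose composite is $\varpi^n$. Let $\sigma\colon\omega[-n]\to\cR$ be the map induced by the first two arrows. We have $\cR\otimes^{\mathbb L}\Z/p\simeq R\nu_*(\cO^+/p)$. Thus $\sigma$ induces a map
\[
\sigma_L\colon \rH^j(X_k,L)\otimes_k\cO_C/p\longrightarrow \rH^{j+n}(X^{\ad},(L\otimes\omega^{-1})^+/p).
\]
Set $\theta\coloneqq\sigma_{\cO}(1)$. Since $\sigma$ is $\cO_\fX$-linear, $\sigma_L(\gamma)=\pm\gamma\cup\theta$. The map $\tau^{\leq n}\cR\to\cR$ is an almost isomorphism, so the kernel of $\sigma_L$ is killed by $\fm\varpi^n$. Hence $\fm\varpi^nc$ kills $\gamma\otimes1$, whose annihilator is $p\cO_C$.
\end{proof}

\subsection{Descent to projective space, Part 1}

Fix $N$ divisible by $p$ and sections $s_0,\dots,s_M$ generating $\omega_{X_C}^N$. Let $g\colon X_C\to P$, $\cN_i$ and $\cB$ be as in \S\ref{subsec-twisted}, with $B=\omega_{X_C}$. If $\cF$ is a bounded above complex of $b$-twisted sheaves, a morphism $g_b^*\cF\to\Lambda$ in the derived category induces a map
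\begin{equation}\label{eq-pullback}
\rH^j(P^{\ad},\Phi_b\cF)\longrightarrow \rH^j(X^{\ad},\cB^b/p).
\end{equation}

\begin{defn}
A class $\gamma\in \rH^j(X^{\ad},\cB^b/p)$ \emph{descends to} $\cF$ if $\fm\gamma$ lies in the image of \eqref{eq-pullback} for some morphism $g_b^*\cF\to\Lambda$.
\end{defn}

Pull-back commutes with tensor products, and $\fm^2=\fm$. So if $\gamma$ and $\gamma'$ descend to $\cF$ and $\cF'$, then $\gamma\cup\gamma'$ descends to $\cF\otimes_\Lambda^{\mathbb L}\cF'$.

\begin{proposition}\label{prop-product}
Let $m\geq2$. Suppose that $\gamma\in \rH^1(X^{\ad},\cB^m/p)$ descends to the sheaf $\cS\coloneqq g_{m*}\Lambda$. Then $\fm\cdot(\gamma\cup\theta')=0$ for every $\theta'\in \rH^n(X^{\ad},\cB^{-1}/p)$.
\end{proposition}

\begin{proof}
Let $\cK\coloneqq Rg_{-1*}\Lambda$, and consider the triangle
\[
\ptau^{\leq n}\cK\longrightarrow\cK\longrightarrow\ptau^{\geq n+1}\cK.
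\]
By Lemma \ref{lem-comparison}, $\theta'$ descends to $\cK$. By Theorem \ref{thm-twisted}(2), we have $\rH^n(P^{\ad},\Phi_{-1}(\ptau^{\geq n+1}\cK))\approx0$. Hence $\theta'$ descends to $\ptau^{\leq n}\cK$, and $\gamma\cup\theta'$ descends to the $(m-1)$-twisted complex
\[
\cF\coloneqq\cS\otimes^{\mathbb L}_\Lambda\ptau^{\leq n}\cK.
\]
Since $\cS$ is a sheaf, the support of $\cH^i(\cF)$ lies in the union of the supports of the $\cH^{i'}(\ptau^{\leq n}\cK)$ with $i'\geq i$. It therefore has dimension at most $n-i$. As $m-1>0$, Theorem \ref{thm-twisted}(1) and Remark \ref{rem-unbounded} give $\rH^{n+1}(P^{\ad},\Phi_{m-1}\cF)\approx0$.
\end{proof}

\subsection{Descent to projective space, Part 2}

We now show that torsion classes satisfy the hypothesis of Proposition \ref{prop-product}, up to a small factor. Set $\delta\coloneqq1$ if the largest power of $p$ dividing $\iota$ divides $m$, and $\delta\coloneqq\varpi$ otherwise.

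\begin{lemma}\label{lem-monodromy}
Let $F$ be a connected component of the reduced fiber of $g$ over a closed point of $U_i$. Then $\cN_i^\iota$ is trivial on $F$.
\end{lemma}

\begin{proof}
It suffices to show that $\cN_i^a|_F$ is trivial whenever $\omega_{X_C}^a$ is globally generated. Choose a section $e$ of $\omega^a$ which is not identically zero on $F$. The function $e^N/s_i^a$ on $F$ is a nonzero constant, which we scale to $1$. For a local root $t$ of $s_i$, the function $e/t^a$ then takes values in $\mu_N$. The element $(e/t^a)[t]^a$ does not depend on $t$, and it trivializes $\cN_i^a|_F$.
\end{proof}

\begin{proposition}\label{prop-torsion}
If $\gamma\in \rH^1(X^{\ad},\cB^m/p)$ is the reduction of a $p$-power torsion class in $\rH^1(X^{\ad},\cB^m)$, then $\delta\gamma$ descends to $\cS$.
\end{proposition}

\begin{proof}
If the torsion class is killed by $p^r$, it is the boundary of a global section of $\cB^m/p^r$. So $\gamma$ is the boundary of that section for the sequence
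\[
0\longrightarrow\cB^m/p\xrightarrow{\ p^r\ }\cB^m/p^{r+1}\longrightarrow\cB^m/p^r\longrightarrow0.
\]
Its image in $\rH^0(P^{\ad},R^1g^{\ad}_*(\cB^m/p))$ is therefore a section of the subsheaf
\[
\coker\bigl(g^{\ad}_*(\cB^m/p^{r+1})\to g^{\ad}_*(\cB^m/p^r)\bigr).
\]
By Lemma \ref{lem-coeff}(2), this subsheaf is almost isomorphic over $U_i^+$ to $\cQ_i\otimes_\fo\cO^+$, where
\[
\cQ_i\coloneqq\coker\bigl(g_*(\cN_i^m/p^{r+1})\to g_*(\cN_i^m/p^r)\bigr).
\]

We claim that $\delta\cQ_i=0$. As $\cQ_i$ is constructible, we may check this at closed points. By proper base change, it suffices to consider a component $F$ as in Lemma \ref{lem-monodromy}. Let $\xi\in\mu_N$ generate the monodromy group of $\cN_i^m|_F$. If $\xi=1$, the map on sections over $F$ is surjective. Otherwise, its target is killed by $\xi-1$. This element is a unit unless $\xi$ has $p$-power order, and in that case it divides $\varpi$. When $\delta=1$, the order of $\xi$ is prime to $p$ by Lemma \ref{lem-monodromy}. The claim follows.

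By the Leray spectral sequence, $\fm\delta\gamma$ lies in $\rH^1(P^{\ad},g_*^{\ad}(\cB^m/p))$. By Lemma \ref{lem-comparison}, this group is almost isomorphic to $\rH^1(P^{\ad},\Phi_m\cS)$.
\end{proof}

\subsection{Proof of the main theorem (Theorem \ref{thm-main})}\label{subsec-proof}

Suppose that the finitely generated $W$-module $\rH^1(X,\omega^m)$ has nonzero torsion. Choose a torsion element $\tau$ which is not divisible by $p$. Its image $\bar\tau\in \rH^1(X_k,\omega^m)$ is nonzero.

Let $\eps>0$ be rational. By Proposition \ref{prop-approx}, we may choose the sections $s_i$ so that $p^\eps\omega^+\subset\cB\subset\omega^+$. We then have maps
\[
p^{m\eps}\colon(\omega^m)^+\to\cB^m,\qquad(\omega^{-1})^+\subset\cB^{-1},\qquad\cB^{m-1}\subset(\omega^{m-1})^+.
\]
Let $\gamma\in \rH^1(X^{\ad},\cB^m/p)$ be the image of $\bar\tau$ under the first map, and $\theta'$ the image of $\theta$ under the second. Then $\gamma$ is the reduction of a torsion class, namely the image of $\tau$. By Propositions \ref{prop-torsion} and \ref{prop-product}, we have $\fm\delta\cdot(\gamma\cup\theta')=0$. Applying the third map gives
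\[
\fm\,\delta\, p^{m\eps}\cdot(\bar\tau\cup\theta)=0.
\]
By Proposition \ref{prop-theta}, $v(\delta)+m\eps+n/(p-1)\geq1$. Since $\eps$ was arbitrary,
\[
v(\delta)+\frac n{p-1}\geq1.
\]
In case (1) the left side is at most $(n+1)/(p-1)<1$. In case (2) it equals $n/(p-1)<1$. This contradiction shows that $\rH^1(X,\omega^m)$ is torsion free. The other formulations follow, because the cokernel of $\rH^0(X,\omega^m)\to \rH^0(X_k,\omega^m)$ is $\rH^1(X,\omega^m)[p]$. \qed

\section{Applications and examples}\label{sec-app}

We prove the three remaining theorems of the introduction.

\subsection{Families over unramified bases}

We compare each point of the base with characteristic zero along a Witt vector valued point. The same device is applied to torsion crystalline cohomology over power series rings in \cite[\S3]{LMP}.

\begin{proof}[Proof of Theorem \ref{thm-family}]
The scheme $S$ is integral, so $S_\Q$ is connected. By Theorem \ref{thm-Siu} and spreading out, $P_m$ is constant on $S_\Q$. Let $s\in S$ have residue characteristic $p>0$, so that $p\geq n+3$. By assumption, $p$ is part of a regular system of parameters of $\cO_{S,s}$. The quotient by the other parameters is a discrete valuation ring with uniformizer $p$. It has a local homomorphism to $W(k)$, where $k$ is an algebraic closure of the residue field of $s$. Theorem \ref{thm-main}, applied to $X\times_S\Spec W(k)$, shows that $P_m(X_s)$ equals the value of $P_m$ on $S_\Q$. Thus $P_m$ is constant on the reduced scheme $S$, and Grauert's theorem gives the result.
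\end{proof}

\subsection{A vanishing theorem in characteristic $p$}

\begin{proof}[Proof of Theorem \ref{thm-vanishing}]
We use the reductions and notations of \S\ref{sec-main}. The bundle $\omega_{X_C}$ is nef, and it is big because its top self-intersection is the same on both fibers. So it is semiample with $\iota=1$. The Stein factorization of $g$ is the birational morphism from $X_C$ to its canonical model, which has canonical singularities. The fibers of a resolution of log terminal singularities are simply connected (\cite{Takayama}). Hence $R^1g_*(\cN_i^m/p)=0$ by proper base change. By Lemma \ref{lem-comparison}, every class in $\rH^1(X^{\ad},\cB^m/p)$ then descends to $\cS$. The argument of \S\ref{subsec-proof} now applies, with $\delta=1$, to any nonzero $\bar\tau\in \rH^1(X_k,\omega^m)$. It gives $n\geq p-1$, a contradiction.
\end{proof}

\subsection{Failure at small primes}

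The examples are free quotients of a product with an elliptic curve, as in the constructions of wild elliptic surfaces in \cite{KU}.

\begin{proof}[Proof of Theorem \ref{thm-sharp}]
Taking a product with an elliptic curve does not change the plurigenera, so it suffices to treat $n=\max(2,p-1)$. Let $G=\Z/p\Z$. Let $E$ be the canonical lift to $W$ of an ordinary elliptic curve. Then $G$ acts freely on $E$ by translations.

If $p=2$, let $X=(E\times E)/G$, where $G$ acts by $-1$ on the first factor and by translation on the second. For odd $m$ we have $P_m(X_K)=0$ and $P_m(X_k)=1$.

Let $p$ be odd. Let a generator $\sigma$ of $G$ act on $H\coloneqq W[x]/(1+x+\dots+x^{p-1})$ by multiplication by $x$, and set $\bbP\coloneqq\Proj\Sym_WH\simeq\bbP^{p-2}_W$. On $H/p$ the operator $\sigma$ has a single Jordan block. So $G$ has a unique fixed point on $\bbP_k$, and $\bbP\to\bbP/G$ is \'etale at all other points of $\bbP_k$. Choose a large integer $d$, divisible by $p$, such that the invariant forms of degree $2d$ embed $\bbP/G$. By Bertini's theorem, a general such form $F$ defines a hypersurface of $\bbP$ which is smooth over $W$. Let $V\to\bbP$ be the double cover $z^2=F$, with $G$ acting trivially on $z$. Then $V$ is smooth and $\omega_V\simeq\cO(a)$, where
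\[
a=d-(p-1)>0,\qquad a\equiv1\pmod p.
\]
This isomorphism is equivariant, since $W^\times$ has no element of order $p$.

Set $X\coloneqq(V\times E)/G$. It is smooth and projective of relative dimension $p-1$. Its canonical bundle is semiample, since this is true on the finite \'etale cover $V\times E$. For $R=W$ or $k$, we have $\rH^0(X_R,\omega^m)=\rH^0(V_R,\cO(ma))^G$. This has $(\Sym^{ma}H\otimes R)^G$ as a direct summand, compatibly with reduction. It therefore suffices to find, in each degree $j=1+pc$, an invariant form modulo $p$ which has no invariant lift.

The linear form $\ell=(x-1)^{p-2}\in H$ is invariant modulo $p$. The product $\mu\in\Sym^pH$ of the $p$ linear forms $1,x,\dots,x^{p-1}$ is invariant. So $\ell\mu^c$ is invariant modulo $p$. Let $\lambda\colon\Sym H\to W[\zeta_p]$ be the ring homomorphism extending the isomorphism $H\simeq W[\zeta_p]$ with $x\mapsto\zeta_p$. For $h$ of degree $j$ we have $\lambda(\sigma h)=\zeta_p\lambda(h)$, so $\lambda$ vanishes on invariant forms of degree $j$. But $\lambda(\ell\mu^c)$ is a unit times $\varpi^{p-2}$, which is not divisible by $p$. Hence $\ell\mu^c$ is not congruent modulo $p$ to an invariant form.
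\end{proof}

\appendix

\section{Background on the cohomology of $\cO^+/p$}\label{appendix}

We collect the known results from $p$-adic geometry that are used above. The \'etale site of a proper rigid space over $C$ has finite cohomological dimension for $p$-torsion sheaves (\cite[\S2.8]{Huber}). The cohomology of $\cO^+/p$ is the same on the \'etale and pro-\'etale sites, and $\widehat\cO^+/p=\cO^+/p$ (\cite[Cor.~3.17, Lem.~4.2]{Scholze1}). We write $\nu$ for the projection from either site to the Zariski site of a formal model.

\begin{theorem}[{\cite[Thm.~3.13]{Scholze2}}]\label{thm-primitive}
Let $g$ be a proper morphism of schemes of finite type over $C$, and $\cF$ a constructible $\F_p$-sheaf on its source. Then the natural map
\[
Rg_*\cF\otimes_{\F_p}\cO^+/p\longrightarrow Rg^{\ad}_*(\cF\otimes_{\F_p}\cO^+/p)
\]
is an almost isomorphism.
\end{theorem}

\begin{theorem}[{\cite[\S\S1.2, 1.4]{Zavyalov1}}]\label{thm-coherent}
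Let $\mathfrak Z$ be an admissible formal $\cO_C$-scheme with generic fiber of dimension $d$. The sheaves $R^i\nu_*(\cO^+/p)$ on its reduction modulo $p$ are quasi-coherent and almost coherent, and they are almost zero for $i>d$. For every $c\in\fm$, each of them receives a map from a finitely presented sheaf whose kernel and cokernel are killed by $c$.
\end{theorem}

\begin{theorem}[\cite{Zavyalov2}]\label{thm-duality}
Let $Z$ be a smooth connected projective $C$-variety of dimension $d$, and $L$ a line bundle on a flat projective model of $Z$. There is a trace map such that the pairing
\[
R\Gamma(Z^{\ad},L^+/p)\otimes^{\mathbb L}R\Gamma(Z^{\ad},(L^{-1})^+/p)\to R\Gamma(Z^{\ad},\cO^+/p)\to\cO_C/p\,[-2d]
\]
is perfect in the almost derived category of $\cO_C/p$.
\end{theorem}

More precisely, Zavyalov proves that $R\nu_*(\cO^+/p)$ is almost self-dual for Grothendieck duality on a model with reduced special fiber; see steps (5) and (6) of \cite[\S1.2]{Zavyalov2}. Every model is dominated by such a model, and the stated form follows by twisting with $L$ and taking cohomology.

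\begin{theorem}\label{thm-HT}
Let $X$ be smooth and proper over $W$ of relative dimension $n\geq1$. Let $\fX$ be the $p$-adic completion of $X_{\cO_C}$, and set $\cR\coloneqq R\nu_*\widehat\cO^+\in D(\cO_\fX)$.
\begin{enumerate}
\item[(1)] {\rm(\cite[Lem.~5.6]{Scholze1})} $\cH^i(\cR)\approx0$ for $i>n$.
\item[(2)] {\rm(\cite[\S6, Thm.~8.3]{BMS})} After trivializing the twists, there are isomorphisms
\[
\cH^i(\cR)/\cH^i(\cR)[\varpi]\simeq\cH^i(L\eta_\varpi\cR)\simeq\Omega^i_{\fX/\cO_C}.
\]
There is a natural map $L\eta_\varpi\cR\to\cR$, given on $\cH^i$ by multiplication by $\varpi^i$.
\item[(3)] {\rm(\cite[Thm.~4.1]{Min})} If $n\leq p-1$, then $L\eta_\varpi\cR\simeq\bigoplus_i\Omega^i_{\fX/\cO_C}[-i]$ in $D(\cO_\fX)$, compatibly with the isomorphisms in {\rm(2)}.
\end{enumerate}
\end{theorem}

\end{document}
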